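\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[a4paper,centering]{geometry}
\usepackage[colorlinks,urlcolor=blue,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\BB}{\mathbf{B}}
\newcommand{\cc}{\mathsf{c}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\esssup}{ess\,sup}
\title{The exact threshold for blow-up in the slightly supercritical
  hyperdissipative Navier--Stokes system}
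\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
  Barbato, Morandin and Romito proved that the generalized
  Navier--Stokes system is globally regular when its dissipation obeys
  a logarithmically supercritical lower bound conjectured by Tao. We
  prove the converse in every dimension $d\geq3$. Whenever their
  integral condition fails, there is a dissipation obeying the lower
  bound for which a smooth solution blows up in finite time. The
  nonlinearity is the true one, and there is no external force.
\end{abstract}

\section{Introduction}

Let $d\geq3$. We study the system
\begin{equation}\label{e:gnse}
  \begin{cases}
    \partial_t u+(u\cdot\nabla)u+\nabla p+D^2u=0,\\
    \nabla\cdot u=0,
  \end{cases}
\end{equation}
for periodic velocity fields on $[0,2\pi]^d$ with zero mean. Here $D$
is a Fourier multiplier with an even symbol $m\geq0$, about which one
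assumes that
\begin{equation}\label{e:lower}
  m(k)\geq\frac{|k|^{\frac{d+2}4}}{G(|k|)}
\end{equation}
for a non--decreasing function $G:[0,\infty)\to(0,\infty)$. For
constant $G$ global regularity goes back to Lions \cite{Lio1969}. Tao
\cite{Tao2009} obtained it when $\int_1^\infty s^{-1}G(s)^{-4}\,ds$
diverges, and a heuristic argument led him to the weaker condition
\begin{equation}\label{e:bmr}
  \int_1^\infty\frac{ds}{sG(s)^2}=\infty.
\end{equation}
Barbato, Morandin and Romito \cite[Theorem 1.1]{BMR2014} confirmed
this. If \eqref{e:lower} and \eqref{e:bmr} hold, and
\begin{equation}\label{e:mono}
  x^{-\frac{d+2}4}G(x)\quad\text{is eventually non--increasing},
\end{equation}
then every smooth initial condition generates a global smooth solution.

The evidence that \eqref{e:bmr} is optimal comes from equations with a
different nonlinearity, namely the averaged equations of
\cite{Tao2016}. For \eqref{e:gnse} itself, Tao observed in
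\cite{Tao2009} that to pass beyond \eqref{e:bmr} one would have to
prevent the energy from concentrating. Our main result shows that under
the hypothesis \eqref{e:lower} this cannot be done.

\begin{theorem}\label{t:main}
  Let $d\geq3$ and $\varepsilon\in(0,\frac12)$, and let
  $G:[0,\infty)\to(0,\infty)$ be non--decreasing with
  \begin{equation}\label{e:conv}
    \int_1^\infty\frac{ds}{sG(s)^2}<\infty.
  \end{equation}
  Then there are an even symbol $m$ with
  \[
    \frac{|k|^{\frac{d+2}4}}{G(|k|)}\leq m(k)
      \leq C|k|^{\frac{d+2}4+\varepsilon},
      \qquad k\in\Z^d\setminus\{0\},
  \]
  a time $T<\infty$, and a non--zero solution $u$ of \eqref{e:gnse},
  smooth on $[0,T)\times[0,2\pi]^d$, with the following property. As
  $t\uparrow T$, $u(t)$ converges weakly in $L^2$ to a field $u_T$, and
  \[
    \inf_{t<T}\|u(t)\|_{L^2}^2\geq(1-\varepsilon)\|u(0)\|_{L^2}^2,
    \qquad
    \|u_T\|_{L^2}^2\leq\varepsilon\|u(0)\|_{L^2}^2.
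  \]
  In particular $\|u(t)\|_{H^s}\to\infty$ as $t\uparrow T$ for every
  $s>0$.
\end{theorem}

Thus nearly all of the initial energy escapes to infinite frequency at
one instant. Smooth solutions are unique, so together with
\cite{BMR2014} we obtain a characterization.

\begin{corollary}\label{c:iff}
  Let $d\geq3$ and let $G$ be non--decreasing and satisfy
  \eqref{e:mono}. The system \eqref{e:gnse} has a global smooth
  solution for every symbol satisfying \eqref{e:lower} and every smooth
  initial condition if and only if \eqref{e:bmr} holds.
\end{corollary}

For example, in dimension three the bound
\[
  m(k)^2\geq\frac{|k|^{5/2}}{\log|k|\,(\log\log|k|)^{\delta}}
  \qquad\text{for large }|k|
\]
guarantees regularity exactly when $\delta\leq1$.

\begin{remark}
  The theorem decides the problem in the class of symbols in which
  \cite{Tao2009,BMR2014} pose it. Our symbol is not radial and it
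  oscillates between the two bounds of the theorem. We make no claim
  about the particular symbol that gives equality in \eqref{e:lower},
  nor about the Leray $\alpha$--models of \cite{BMR2014} with a filter
  of positive order. The restriction $d\geq3$ is needed, since in the
  plane the enstrophy is non--increasing for every symbol.
\end{remark}

The closest earlier constructions are those of Tao \cite{Tao2016} and
Miller \cite{Mil2023}, who both place a dyadic model inside a fluid
equation. Tao changes the nonlinearity. Miller keeps
$(u\cdot\nabla)u$, replaces the Leray projection by a projection on a
lacunary set of modes with fixed polarizations, and obtains blow-up for
the dissipation $(-\Delta)^\alpha$ with $\alpha<\log3/(6\log2)$. We owe
to these papers the idea of confining the dynamics to selected modes.
For blow-up in shell models see \cite{KatPav2005,JeoLi2015} and the
recent papers \cite{Pal2026,CDP2026}. Singularities have also been
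announced for the usual Laplacian, with a smooth force in
\cite{OAI2026} (see also \cite{LeiRen2026}) and without one (see the
account in \cite[Section 1.1]{ABL2026}). There the order of the
dissipation is lower than critical by a fixed power. In the other
direction, Colombo and Haffter \cite{ColHaf2021} go below the critical
power by an amount that depends on the data.

The difficulty in reaching \eqref{e:bmr} is that there is nothing to
spare. The series $\sum_jG(2^j)^{-2}$ may converge arbitrarily slowly.
So each octave has to be crossed at a fixed fraction of the largest
speed allowed by the energy, and the fractions of energy left behind
have to be summable. The proof rests on two constructions. The first
reverses the reduction to a shell model made in \cite{BMR2014}. We find
sets of modes, of positive density, on which the Euler nonlinearity
reproduces a prescribed dyadic model at full strength, with a relative
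error that tends to zero geometrically. The modes outside these sets
are suppressed by a slightly larger dissipation. The second is a
solution of a dyadic model that empties every shell completely.

Section~\ref{s:embed} contains the first construction and
Section~\ref{s:cascade} the second. In Section~\ref{s:remainder} we
correct the resulting approximate solution by adjusting its initial
condition, and prove Theorem~\ref{t:main}. An elementary lemma on
congruences is proved in Appendix~\ref{s:arith}.

\section{From the dyadic equation to a set of Fourier modes}\label{s:embed}

In this section we show that a family of dyadic models can be found
inside the Euler nonlinearity. Throughout the paper
\[
  \sigma=\frac{d+2}2,\qquad\rho=\frac32,\qquad
  N_j=\rho^j,\qquad\lambda_j=N_j^\sigma,\qquad j\in\Z.
\]

\subsection{The shell embedding}

All our velocities are odd in $x$. We write them as
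$u(x)=i\sum_ku_ke^{ik\cdot x}$ with
\[
  u_k\in\R^d,\qquad u_{-k}=-u_k,\qquad u_k\cdot k=0,
\]
call such a sequence a \emph{field}, and set $\|u\|^2=\sum|u_k|^2$. For
fields, \eqref{e:gnse} reads
\begin{equation}\label{e:fourier}
  u'+Au=B(u,u),
\end{equation}
where $A=D^2$,
\[
  B(u,v)_k=\frac12P_k\sum_{k'+k''=k}
    \bigl[(u_{k'}\cdot k)v_{k''}+(v_{k''}\cdot k)u_{k'}\bigr],
\]
and $P_k$ is the orthogonal projection onto $k^\perp$.

Given real sequences $(a_j)_{j\in\Z}$ and $(b_j)_{j\in\Z}$, the dyadic
nonlinearity is
\begin{equation}\label{e:Q}
  Q_j(X)=\omega_{j-1}X_{j-1}-\omega_jX_{j+1},\qquad
  \omega_j=\lambda_j(a_jX_j+b_jX_{j+1}).
\end{equation}
It is the usual combination of the Katz--Pavlovi\'c and Obukhov terms
\cite{KisZla2005,JeoLi2015}, with variable coefficients. We say that a
sequence \emph{settles} if it converges as $j\to+\infty$ along the even
integers and along the odd integers.

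\begin{theorem}\label{t:embed}
  There are $c_0,\mathcal E>0$ and an even integer $R$, depending only
  on $d$, with the following property. Suppose that $(a_j)$ and $(b_j)$
  settle and are bounded by $c_0$. Then there are pairwise disjoint
  symmetric sets
  \[
    \Omega_j\subset\{k\in\Z^d:2N_j\leq|k|\leq41N_j\},\qquad j\geq0,
  \]
  and fields $\Phi_j$ supported in $\Omega_j$, such that the following
  hold. Here $\mathcal H_j$ is the space of fields supported in
  $\Omega_j$ and $\Pi_j$ is the projection onto it.
  \begin{enumerate}
  \item If three frequencies in $\bigcup_j\Omega_j$ add up to zero,
    their indices $j$ differ by at most one.
  \item $\|\Phi_j\|^2\to\mathcal E$.
  \item If $U=\sum_{j\geq0}X_j\Phi_j$ and $X_{-1}=0$, then
    \[
      \|\Pi_jB(U,U)-Q_j(X)\Phi_j\|
        \leq C\lambda_jN_j^{-1}\sum_{|i-j|\leq1}X_i^2.
    \]
  \item There are Hilbert spaces $H_j$, $j\in\Z$, and compact operators
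    $T_{jil}:H_l\to H_j$, $i,l\in\{j-1,j,j+1\}$, all unchanged when $R$
    is added to the indices, and there are isometries
    $E_j:\mathcal H_j\to H_j$, such that in operator norm
    \[
      2\lambda_j^{-1}E_j\Pi_jB(\Phi_i,E_l^*\,\cdot\,)-T_{jil}\to0
      \qquad\text{as }j\to+\infty.
    \]
  \end{enumerate}
\end{theorem}

The proof is at the end of the section. We first solve the
corresponding problem for continuous frequencies.

\subsection{Swirls and catalysts}

For bounded, compactly supported vector fields on $\R^d$ set
\[
  \BB(u,v)(K)=P_K\int\bigl[(u(K-K')\cdot K)v(K')
    +(v(K')\cdot K)u(K-K')\bigr]\,dK'.
\]
A \emph{frame} is an orthonormal triple $(e,e',e'')$. Given a frame, we
write
\[
  s=K\cdot e,\qquad r(K)=\dist(K,\R e),\qquad
  JK=(K\cdot e')e''-(K\cdot e'')e'.
\]
For an even function $f$ and an odd function $\chi$ we consider the
\emph{swirl} of radius $r_0$ and the \emph{catalyst}
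\begin{equation}\label{e:swirl}
  \psi(K)=f(s)\one_{\{r(K)\leq r_0\}}JK,\qquad
  c(K)=\chi(s)\one_{\{r(K)\leq5/2\}}\bigl(|JK|^2e+sJ^2K\bigr).
\end{equation}
Both are odd and orthogonal to $K$. The next identity is a form of the
transport of angular momentum in an axisymmetric flow.

\begin{lemma}\label{l:swirl}
  There is $\kappa_0=\kappa_0(d)>0$ such that, if
  $r(K)\leq\frac52-r_0$,
  \[
    \BB(c,\psi)(K)=-\kappa_0r_0^{d+1}\,s\,(\chi*f)(s)\,JK.
  \]
  If $\psi,\psi'$ are swirls with the same frame and with profiles
  $f,f'$, then $\BB(\psi,\psi')(K)=(f*f')(s)\,\Gamma(K)$, where
  $\Gamma$ depends only on the frame and the radii.
\end{lemma}

\begin{proof}
  Let $h=K-K'$ and $s_h=h\cdot e$. The cutoff in $r(h)$ equals one on
  the domain of integration. We integrate first in the component of
  $K'$ orthogonal to $e$, over the ball of radius $r_0$. Odd moments
  vanish and the matrix of second moments is $\mu I$, with
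  $\mu=\frac12\kappa_0r_0^{d+1}$. Hence
  \begin{align*}
    \int|Jh|^2JK'&=-2\mu JK,&
    \int(J^2h\cdot K)JK'&=\mu JK,\\
    \int(JK'\cdot K)|Jh|^2&=0,&
    \int(JK'\cdot K)J^2h&=-\mu JK.
  \end{align*}
  Up to the factor $\chi(s_h)f(s-s_h)$, the first term of $\BB$ gives
  $\mu(-2s+s_h)JK$ and the second gives $-\mu s_hJK$. Their sum is
  $-2\mu sJK$, which is orthogonal to $K$, and the formula follows by
  integrating in $s_h$. The last claim holds because $JK'$ and $Jh$ do
  not depend on $K'\cdot e$.
\end{proof}

For a frame $\alpha$, whose objects we mark with the subscript
$\alpha$, define
\[
  Z_\alpha=\{2\leq|s_\alpha|\leq40,\ r_\alpha(K)\leq1\},\qquad
  \psi_\alpha=\one_{Z_\alpha}J_\alpha K,\qquad
  \phi_\alpha=|s_\alpha|\,\psi_\alpha.
\]
A shell will contain modes of amplitude $\phi_\alpha$ with density
proportional to $1/|s_\alpha|$, so that its mean field is the swirl
$\psi_\alpha$. The next shell is obtained by the $L^2$ isometry
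$v^+(K)=\rho^{-d/2}v(K/\rho)$.

\begin{lemma}\label{l:cover}
  There are a finite set $\mathcal A$ of frames and $c>0$ such that
  $\sum_{\alpha\in\mathcal A}\psi_\alpha\otimes\psi_\alpha\geq cP_K$
  for $\frac52\leq|K|\leq\frac{79}2$.
\end{lemma}

\begin{proof}
  Fix such a $K$ and a unit vector $e''\perp K$. Since $d\geq3$, there
  is a unit vector $e\perp e''$ close to $K/|K|$ and different from it.
  Let $e'$ be the direction of $K-(K\cdot e)e$. For this frame $K$ is
  interior to $Z_\alpha$ and $J_\alpha K$ is a non--zero multiple of
  $e''$. Let $e''$ run over a basis of $K^\perp$ and use compactness.
\end{proof}

So every bounded odd vector field $v$ that is orthogonal to $K$ and
supported in this annulus can be written as
\begin{equation}\label{e:expand}
  v=\sum_{\beta\in\mathcal A}\gamma_\beta\psi_\beta,\qquad
  \gamma_\beta=\psi_\beta\cdot
    \Bigl(K\otimes K+\sum_\alpha\psi_\alpha\otimes\psi_\alpha\Bigr)^{-1}v,
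\end{equation}
with bounded even scalar coefficients. In this way a shell will supply
catalysts for its own swirls and for those of its neighbours.

We now cut the swirls into slices of thickness $\eta$, where $1/\eta$
is a large integer. A \emph{source} is a point
$x\in\eta(\Z+\frac12)$ with $2<|x|<40$, and a \emph{target} is a point
$y\in\eta(\Z+\frac12)$ with $3<|y|<60$. The pair $(x,y)$ is
\emph{admissible} if $4+\eta\leq|y-x|\leq39-\eta$ and the three numbers
$|x|$, $|y|$, $|y-x|$ are at mutual distance at least $2\eta$.

\begin{lemma}\label{l:weights}
  If $\eta$ is small, there are $W>0$ and integers $w(x,y)$, indexed by
  the admissible pairs with $y>x$, such that
  \[
    \sum_{y-x=h}w(x,y)=0,\quad
    \sum_{|y|=\upsilon}w(x,y)\sgn y=W,\quad
    \sum_{|x|=\xi}w(x,y)\sgn x=\rho^2W
  \]
  for all $h$, all targets $\upsilon>0$ and all sources $\xi>0$.
\end{lemma}

\begin{proof}
  The system has rational coefficients, so it is enough to solve it
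  over $\R$ with $W=1$. By duality, we have to show that if $F_1,F_2$
  are odd functions on the sources and on the targets, and
  \begin{equation}\label{e:pexider}
    F_2(y)-F_1(x)=F_3(y-x)
  \end{equation}
  for some $F_3$ and all admissible pairs with $y>x$, then
  $\sum_{\upsilon>0}F_2(\upsilon)=\rho^2\sum_{\xi>0}F_1(\xi)$. If we
  extend $F_3$ as an odd function, \eqref{e:pexider} holds for all
  admissible pairs.

  Call a pair of real numbers \emph{good} if $4<|y-x|<39$ and $|x|$,
  $|y|$, $|y-x|$ are distinct. This is an open condition. Every
  $x\in[2,40]$ forms a good pair with some $y\in(3,60)$, and every
  $y\in[3,60]$ with some $x\in(2,40)$. By compactness, for small
  $\eta$, any three consecutive positive sources form admissible pairs
  with two consecutive positive targets. Likewise any two consecutive
  positive targets form admissible pairs with two consecutive positive
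  sources. Comparing \eqref{e:pexider} at $(x,y)$ and at
  $(x+\eta,y+\eta)$, we find that all increments of $F_1$ and $F_2$ on
  the positive side have one common value. Therefore
  \[
    F_1(x)=cx+c_1\sgn x,\qquad F_2(y)=cy+c_2\sgn y.
  \]
  There are admissible pairs with $y-x=20$ near each of the good pairs
  $(10,30)$, $(-30,-10)$ and $(-7,13)$. They give
  $c_2-c_1=c_1-c_2=c_1+c_2$, so $c_1=c_2=0$. Finally
  $\eta\sum\upsilon=\int_3^{60}s\,ds=\rho^2\int_2^{40}s\,ds
  =\rho^2\eta\sum\xi$.
\end{proof}

Fix such $\eta$ and $w$. Let $\psi_{\alpha,x}$ be the restriction of
$\psi_\alpha$ to the slice $\bigl||s|-|x|\bigr|\leq\eta/2$, and let
$\psi^+_{\alpha,y}$ be the restriction of $\psi_\alpha^+$ to the slice
$\bigl||s|-|y|\bigr|\leq\eta/2$. Points on the boundary between two
slices are assigned to one of them. For $h>0$ let $c_{\alpha,h}$ be the
catalyst \eqref{e:swirl} with
\[
  \chi(s)=\one_{\{|s+h|\leq\eta\}}-\one_{\{|s-h|\leq\eta\}},
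\]
and let
$D_{\alpha,h}=\{\bigl||s|-h\bigr|\leq\eta,\ r(K)\leq\frac52\}$. The
next proposition says that these catalysts turn one shell into the next
without being changed themselves.

\begin{proposition}\label{p:gate}
  Let $\kappa_1=\kappa_0\eta W\rho^{d/2+2}$. For every frame $\alpha$,
  \begin{align*}
    \sum_{|y|=\upsilon}w(x,y)\,\BB(c_{\alpha,y-x},\psi_{\alpha,x})
      &=\kappa_1\phi_\alpha^+
      &&\text{on the slice $\upsilon$ of }\rho Z_\alpha,\\
    \sum_{|x|=\xi}w(x,y)\,\BB(c_{\alpha,y-x},\psi^+_{\alpha,y})
      &=-\kappa_1\phi_\alpha
      &&\text{on the slice $\xi$ of }Z_\alpha,\\
    \sum_{y-x=h}w(x,y)\,\BB(\psi_{\alpha,x},\psi^+_{\alpha,y})
      &=0
      &&\text{on }D_{\alpha,h}.
  \end{align*}
\end{proposition}

\begin{proof}
  Let $h=y-x$ and let $f_x,f_y$ be the indicator functions of the two
  slices, as even functions of $s$. Since $|x|,|y|,h\geq2$, only one
  pair of intervals contributes to each of the following convolutions:
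  \begin{align*}
    (\chi*f_x)(s)&=-\eta&&\text{for }|s-y|\leq\eta/2,\\
    (\chi*f_y)(s)&=\eta&&\text{for }|s-x|\leq\eta/2,\\
    (f_x*f_y)(s)&=\eta-|s-h|&&\text{for }|s-h|\leq\eta.
  \end{align*}
  The first two are odd in $s$ and the third is even. On
  $\rho Z_\alpha$ we have $\psi_\alpha^+=\rho^{-d/2-1}JK$ and
  $\phi_\alpha^+=\rho^{-d/2-2}|s|JK$. By Lemma~\ref{l:swirl}, with
  $r_0=1$ and $r_0=\rho$, on the respective slices
  \[
    \BB(c_{\alpha,h},\psi_{\alpha,x})
      =\kappa_0\eta\rho^{\frac d2+2}(\sgn y)\phi_\alpha^+,\qquad
    \BB(c_{\alpha,h},\psi^+_{\alpha,y})
      =-\kappa_0\eta\rho^{\frac d2}(\sgn x)\phi_\alpha.
  \]
  On $D_{\alpha,h}$, $\BB(\psi_{\alpha,x},\psi^+_{\alpha,y})$ depends on
  $(x,y)$ only through $h$. Now apply Lemma~\ref{l:weights}.
\end{proof}

\subsection{The sets of modes}

It remains to arrange that exactly the interactions of
Proposition~\ref{p:gate} take place, with the weights $w$. We divide
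each shell into finitely many pieces, list the triples of pieces that
should interact, and enforce the list by congruences.

\paragraph{Pieces.}
Let $\mathcal C$ be the finite set of triples $\cc=(\alpha,h,i)$, where
$\alpha\in\mathcal A$, $h=y-x>0$ for some admissible pair, and
$i\in\{0,1\}$. The index $i$ tells whether the catalyst for the link
between the shells $j$ and $j+1$ is taken from the shell $j$ or from
the shell $j+1$. Set $D_\cc=\rho^{-i}D_{\alpha,h}$. This set lies in
the annulus of Lemma~\ref{l:cover}. By \eqref{e:expand} there are
bounded even functions $\gamma_{\cc,\beta}$, supported in $D_\cc$, with
\[
  c_{\alpha,h}=\sum_\beta\gamma_{\cc,\beta}\psi_\beta\quad(i=0),\qquad
  c_{\alpha,h}=\sum_\beta(\gamma_{\cc,\beta}\psi_\beta)^+\quad(i=1).
\]

A \emph{piece} is a list
$\ell=(\beta,\xi,\upsilon,(\epsilon_\cc)_{\cc\in\mathcal C},\epsilon)$,
where $\beta\in\mathcal A$, $\xi$ is a positive source, $\upsilon$ is a
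positive target, $\epsilon_\cc\in\{0,\pm1\}$ and $\epsilon\in\{\pm1\}$.
Its \emph{support} $Z_\ell$ is the set of those $K$ in the slice $\xi$
of $Z_\beta$ such that $\rho K$ is in the slice $\upsilon$ of
$\rho Z_\beta$ and, for every $\cc$, $K\in D_\cc$ if and only if
$\epsilon_\cc\neq0$. Pieces with empty support are discarded. The
\emph{amplitude} of $\ell$ is $\phi_\ell=\epsilon\phi_\beta$, and its
\emph{density} in the shell $j$ is
\[
  \theta_{j,\ell}=\frac{\one_{Z_\ell}}{|s_\beta|}
    \prod_{\cc:\,\epsilon_\cc\neq0}
    \frac{1+\epsilon_\cc\tau_{j,\cc}\gamma_{\cc,\beta}}2,
  \qquad
  \tau_{j,\cc}=
  \begin{cases}a_j/\kappa,&i=0,\\ b_{j-1}/\kappa,&i=1.\end{cases}
\]
The constant $\kappa=\kappa(d)>0$ is fixed below, and $c_0$ is then
chosen so that $|\tau_{j,\cc}\gamma_{\cc,\beta}|\leq1$. Thus
$0\leq\theta_{j,\ell}\leq1$. Summing over the pieces with given $\beta$
and $\epsilon$, we get
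\begin{equation}\label{e:pieces}
  \sum\theta_{j,\ell}\phi_\ell=\epsilon\psi_\beta,\qquad
  \sum\epsilon_\cc\theta_{j,\ell}\phi_\ell
    =\epsilon\,\tau_{j,\cc}\gamma_{\cc,\beta}\psi_\beta.
\end{equation}
If $\xi$ or $\upsilon$ is also given, the first sum is restricted to
the corresponding slice.

\paragraph{Triads.}
For every $j$, every frame $\alpha\in\mathcal A$, every pair with
$w(x,y)\neq0$ and every $i\in\{0,1\}$, put $\cc=(\alpha,y-x,i)$. We
list, $|w(x,y)|$ times each, all triples formed by
\begin{itemize}
\item a piece $\ell$ of the shell $j$ with frame $\alpha$ and
  $\xi=|x|$,
\item a piece $\ell'$ of the shell $j+1$ with frame $\alpha$ and
  $\upsilon=|y|$,
\item a piece $\ell''$ of the shell $j+i$ with $\epsilon''_\cc\neq0$,
\end{itemize}
whose signs satisfy
$\epsilon\epsilon'\epsilon''=\epsilon''_\cc\sgn w(x,y)$. These are the
\emph{triads of the link $j$}. By admissibility,
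\begin{equation}\label{e:sep}
  \text{the symmetric sets }Z_\ell,\ \rho Z_{\ell'},\ \rho^iZ_{\ell''}
  \text{ are at mutual distance}\geq\eta/2.
\end{equation}
In particular the three members of a triad are distinct.

Fix an even $R$ with $\rho^R>124/\eta$. We identify shells modulo $R$
and apply Lemma~\ref{l:arith} to the resulting finite list of triads.
This gives an integer $q$ and pairwise disjoint symmetric sets
$S_{j,\ell}\subset(\Z/q\Z)^2$, periodic in $j$ and of equal
cardinality. They do not depend on $(a_j)$, $(b_j)$. We set
$\kappa=2\kappa_1q^{-2}$.

\begin{proof}[Proof of Theorem~\ref{t:embed}]
  Call $k\in\Z^d$ \emph{eligible} for $(j,\ell)$ if $k/N_j\in Z_\ell$
  and $(k_1,k_2)\bmod q\in S_{j,\ell}$. Then $2N_j\leq|k|\leq41N_j$, so
  $k$ is eligible for at most one pair $(j,\ell)$. Independently for
  each pair $\pm k$ eligible for some $(j,\ell)$ with $j\geq0$, put
  $\pm k$ in $\Omega_j$ with probability $\theta_{j,\ell}(k/N_j)$.
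  Define
  \[
    (\Phi_j)_k=N_j^{-d/2}\phi_\ell(k/N_j)\quad(k\in\Omega_j),\qquad
    \Psi_j=\mathbb E\,\Phi_j.
  \]

  \emph{Step 1: the interactions.} Let three eligible frequencies add
  up to zero. By Lemma~\ref{l:arith} their pieces form a triad of a
  link $j$, and their shells are $j+n_1R$, $j+1+n_2R$, $j+i+n_3R$. We
  may assume that $\max n_l=0$. The frequencies with $n_l<0$ have size
  at most $62\rho^{-R}N_j<\eta N_j/2$. A frequency with $n_l=0$ has
  size at least $2N_j$, and by \eqref{e:sep} the sum of two of them has
  size at least $\eta N_j/2$. Hence $n_1=n_2=n_3=0$. This proves
  claim~1, and it shows that only the listed triads interact.

  \emph{Step 2: the mean field.} Let $\bar U=\sum X_j\Psi_j$ and let
  $k$ be eligible for $(j,\ell)$. By Lemma~\ref{l:arith}, each listed
  triad that contains $(j,\ell)$ contributes to $B(\bar U,\bar U)_k$ a
  sum over one coset of $q\Z^2\times\Z^{d-2}$. If the triad belongs to
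  the link $n\in\{j-1,j\}$, this is a Riemann sum for
  \[
    q^{-2}N_n\,\BB(v,v')(k/N_n),
  \]
  multiplied by the two coefficients $X$ of the other members. Here
  $v,v'$ are the products of density and amplitude of those members,
  with the map $v\mapsto v^+$ applied to a member of the shell $n+1$.
  The integrands are bounded, have bounded support, and have bounded
  gradient off finitely many hyperplanes and cylinders. So each Riemann
  sum differs from this expression by $O(1)$, uniformly in $k$.

  We add up the contributions using \eqref{e:pieces}. For a fixed sign
  $\epsilon$ of $\ell$, two choices of the other two signs are allowed,
  and this produces the factor $2\epsilon$. The pieces in third
  position add up to $(a_n/\kappa)c_{\alpha,h}$ when $i=0$, and to
  $(b_n/\kappa)c_{\alpha,h}$ when $i=1$. We can therefore apply
  Proposition~\ref{p:gate}. The triads in which $\ell$ is the second
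  member give the coefficient $\omega_{j-1}X_{j-1}$. Those in which it
  is the first give $-\omega_jX_{j+1}$. Those in which it is the third
  give zero, because then $Z_\ell\subset D_\cc$. Thus
  \begin{equation}\label{e:mean}
    B(\bar U,\bar U)_k=Q_j(X)N_j^{-d/2}\phi_\ell(k/N_j)
      +O\Bigl(\sum_{|i-j|\leq1}X_i^2\Bigr).
  \end{equation}
  There are $O(N_j^d)$ such $k$, and $N_j^{d/2}=\lambda_j/N_j$.

  \emph{Step 3: the fluctuations.} At each point of the torus,
  $\Phi_j-\Psi_j$ is a sum of $O(N_j^d)$ independent centred variables
  of size $O(N_j^{-d/2})$. We use Hoeffding's inequality on a grid of
  mesh $N_j^{-d-1}$ and the Borel--Cantelli lemma. Almost surely
  $\|\Phi_j-\Psi_j\|_{L^\infty}\leq CN_j^{1/2}$. Since
  $\sigma\geq\frac52$, it follows that for $|i-j|\leq1$
  \begin{equation}\label{e:fluct}
    \|\Pi_jB(\Phi_i-\Psi_i,v)\|\leq CN_j^{3/2}\|v\|
      \leq C\lambda_jN_j^{-1}\|v\|.
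  \end{equation}
  Together with \eqref{e:mean} this proves claim~3. In the same way,
  almost surely, $\|\Phi_j\|^2-\mathbb E\|\Phi_j\|^2\to0$. The sum of
  the densities $\theta_{j,\ell}$ with a given frame does not depend on
  $j$, and claim~2 follows.

  \emph{Step 4: the linearization.} Eligible frequencies have
  $k_1\neq0$, so a field in $\mathcal H_j$ is determined by its values
  on $\Omega_j^+=\Omega_j\cap\{k_1>0\}$. Let
  $z_k=(k/N_j,(k_1,k_2)\bmod q)$. As $j\to\infty$ in a class modulo $R$
  the densities converge uniformly. By Hoeffding's inequality again,
  almost surely the measures
  $N_j^{-d}\sum_{k\in\Omega_j^+}\delta_{z_k}$ converge weakly to a
  measure $\mathfrak m_j$ on $\R^d\times(\Z/q\Z)^2$. It depends only on
  the class of $j$, and it has a bounded density with compact support.
  We fix a realization with all these properties.

  Let $H_j$ be the $\R^d$--valued $L^2$ space on the disjoint union of
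  this measure space and a half line with Lebesgue measure. Choose a
  grid whose mesh tends to zero so slowly that the sum, over its boxes,
  of the discrepancies between the two measures tends to zero. Assign
  to the points $k\in\Omega_j^+$ disjoint sets $C_k$ of measure
  $N_j^{-d}$. We take $C_k$ inside the box of $z_k$ as long as there is
  room, and in the half line otherwise. The sets placed in the half
  line, and the part of $\mathfrak m_j$ left uncovered, have measure
  $o(1)$. Set
  \[
    E_jv=\sqrt2\,N_j^{d/2}\sum_{k\in\Omega_j^+}v_k\one_{C_k}.
  \]
  This is an isometry.

  By \eqref{e:fluct} we may replace $\Phi_i$ by $\Psi_i$ in claim~4.
  The operator is then an integral operator. Its kernel on
  $C_k\times C_{k'}$ is
  \[
    \lambda_j^{-1}(N_jN_l)^{d/2}P_k
      \bigl[M(k,k-k')-M(k,k+k')\bigr]P_{k'},
  \]
  where $M(k,h)=((\Psi_i)_h\cdot k)I+(\Psi_i)_h\otimes k$. This is a
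  uniformly bounded function of $(z_k,z_{k'})$. Along the class of $j$
  it converges uniformly to a function that is continuous off a closed
  null set. Extend the limit by zero to the half lines. The kernels
  converge to it in $L^2$, so the operators converge in the
  Hilbert--Schmidt norm.
\end{proof}

\section{From the integral condition to a lossless cascade}\label{s:cascade}

We now leave the fluid equation aside and construct the solution of the
dyadic model. The blow-up time is $t=0$. Since
Theorem~\ref{t:embed} accepts any small coefficients that settle, we
are free to tune $a_j$ and $b_j$.

\begin{theorem}\label{t:dyadic}
  There is $\delta_*>0$ with the following property. Suppose that
  \[
    0\leq\nu_j\leq\delta_*\lambda_j,\qquad
    \sum_{j\in\Z}\frac{\nu_j}{\lambda_j}<\infty.
  \]
  Then there are sequences $(a_j)$, $(b_j)$ that settle and are bounded
  by $c_0$, and a solution $(X_j)_{j\in\Z}$ on $(-\infty,0]$ of
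  \begin{equation}\label{e:dyadic}
    X_j'=Q_j(X)-\nu_jX_j,
  \end{equation}
  such that
  \begin{enumerate}
  \item $|X_j(t)|\leq C_p\min\{\lambda_j|t|,(\lambda_j|t|)^{-p}\}$ for
    every $p\geq0$;
  \item the functions $X_j(\cdot/\lambda_j)$ settle in the uniform
    norm;
  \item $\sum_jX_j(t)^2$ has a positive limit as $t\uparrow0$.
  \end{enumerate}
\end{theorem}

Let $\Lambda=\lambda_2>7$, let $L$ be a large constant and set
$L_n=L\Lambda^n$. In this section $C$ does not depend on $L$ until $L$
is fixed. We write $x_{2n}=y_n$, $x_{2n+1}=z_n$ and first consider the
system
\begin{equation}\label{e:aux}
  x_j'=F_j-\nu_jx_j,\qquad
  F_j=r_{j-1}I_{j-1}x_{j-1}-s_jI_jx_{j+1},
\end{equation}
where
\[
  I_{2n}=L_n(z_n+\epsilon_{2n}y_n),\qquad
  I_{2n+1}=L_n(z_n+\epsilon_{2n+1}y_{n+1}).
\]
The parameters $r_j,s_j,\epsilon_j$ are among the unknowns. We do not
ask that $r_j=s_j$. Conservation of energy by the nonlinearity will be
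restored at the end by rescaling the modes.

For $r_j=s_j=1$, $\epsilon_j=0$ and $\nu_j=0$, an isolated triple
$(y_n,z_n,y_{n+1})$ obeys the two--particle Toda equations
\cite{Mos1975}. With $\theta=L_nt+\text{const}$, they have the solution
\[
  y_n=\frac{1-\tanh\theta}2,\qquad
  z_n=S(\theta):=\frac{\sech\theta}{\sqrt2},\qquad
  y_{n+1}=\frac{1+\tanh\theta}2,
\]
which moves all the energy from $y_n$ to $y_{n+1}$. We glue these
solutions together. Let
\[
  t_n=-\Lambda^{-n},\qquad\theta_n=L_n(t-t_n),\qquad
  W_n=\{|\theta_n|\leq L/2\}=[\tfrac32t_n,\tfrac12t_n].
\]
The windows $W_n$ are disjoint. In the variable $\theta_n$, the two
gaps adjacent to $W_n$ have length at least $L/4$. Let
$0\leq\chi\leq1$ be a smooth cutoff with $|\chi'|\leq2$, equal to one
for $|\theta|\leq L/2-1$ and to zero for $|\theta|\geq L/2$. Put
$h=\chi\tanh+(1-\chi)\sgn$ and
\[
  \bar y_n=\tfrac12\bigl(h(\theta_{n-1})-h(\theta_n)\bigr),\qquad
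  \bar z_n=(\chi S)(\theta_n).
\]
We denote by $\bar{\mathbf x}$ these functions together with the
parameters $r_j=s_j=1$, $\epsilon_j=0$.

Let $\mathcal V$ be the space of sequences of pairs of functions
$(f_n,g_n)$ on $(-\infty,0]$, with norm
\[
  \sup_n\ \esssup_t\ \Lambda^{-n}(1+\Lambda^n|t|)^3
    \bigl(|f_n(t)|+|g_n(t)|\bigr).
\]
Let $\mathcal U$ be the space of all
$\mathbf x=(x_j,r_j,s_j,\epsilon_j)_{j\in\Z}$ such that the parameters
are bounded, the $x_j$ are Lipschitz and vanish at $-\infty$ and at
$0$, and $(y_n',z_n')\in\mathcal V$. We give it the natural norm, which
controls $(1+\lambda_j|t|)^2|x_j(t)|$. Define
$\mathcal N_\nu:\mathcal U\to\mathcal V$ by
\[
  \mathcal N_\nu(\mathbf x)_j
    =x_j'-F_j+\nu_j\int_{-\infty}^te^{-\nu_j(t-t')}F_j(t')\,dt'.
\]
If $\mathcal N_\nu(\mathbf x)=0$, then $x_j$ equals the last integral,
and so \eqref{e:aux} holds. The map $\mathcal N_\nu$ is polynomial. On
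the unit ball about $\bar{\mathbf x}$ its first two derivatives are
bounded by $L^C$. Since $F_j$ decays like $(1+\lambda_j|t|)^{-4}$, on
this ball $\mathcal N_\nu-\mathcal N_0$ and its derivative are bounded
by $L^C\sup_j\nu_j/\lambda_j$. Finally
$\|\mathcal N_0(\bar{\mathbf x})\|\leq L^Ce^{-L/2}$.

We say that a map is \emph{local} if its component $n$ depends only on
the components within a fixed distance of $n$. The \emph{shift} is the
scaling symmetry $n\mapsto n+1$, $t\mapsto t/\Lambda$.

\begin{lemma}\label{l:inverse}
  For large $L$ there is a local linear map
  $\mathcal R:\mathcal V\to\mathcal U$, commuting with the shift, such
  that $\|\mathcal R\|\leq L^C$ and
  $\|D\mathcal N_0(\bar{\mathbf x})\mathcal R-I\|\leq L^Ce^{-L/2}$.
\end{lemma}

\begin{proof}
  Denote variations by a hat. We have to solve, up to a small error,
  \begin{multline}\label{e:liny}
    \hat y_n'
    -L_{n-1}\bar z_{n-1}\bigl(2\hat z_{n-1}+\hat r_{2n-1}\bar z_{n-1}
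      +\hat\epsilon_{2n-1}\bar y_n\bigr)\\
    +L_n\bar z_n\bigl(2\hat z_n+\hat s_{2n}\bar z_n
      +\hat\epsilon_{2n}\bar y_n\bigr)=f_n,
  \end{multline}
  \begin{multline}\label{e:linz}
    \hat z_n'-L_n\bigl[(\bar y_n-\bar y_{n+1})\hat z_n
      +\hat\epsilon_{2n}\bar y_n^2
      -\hat\epsilon_{2n+1}\bar y_{n+1}^2\bigr]\\
    -L_n\bar z_n\bigl(\hat y_n-\hat y_{n+1}+\hat r_{2n}\bar y_n
      -\hat s_{2n+1}\bar y_{n+1}\bigr)=g_n.
  \end{multline}

  \emph{Step 1: removing $g$.} Take $\hat y=\hat r=\hat s=0$. The
  function $\Theta(t)=-L_n\int_{t_n}^t(\bar y_n-\bar y_{n+1})$ is
  non--decreasing as $t$ moves away from $t_n$ in either direction. The
  solution of \eqref{e:linz} that vanishes at $t_n$ is
  \[
    \hat z_n(t)=\int_{t_n}^te^{\Theta(t')-\Theta(t)}\tilde g(t')\,dt',
    \qquad
    \tilde g=g_n+L_n\bigl(\hat\epsilon_{2n}\bar y_n^2
      -\hat\epsilon_{2n+1}\bar y_{n+1}^2\bigr),
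  \]
  and $|\hat z_n|\leq\int|\tilde g|$. The conditions
  $\hat z_n(-\infty)=\hat z_n(0)=0$ are two linear equations for
  $(\hat\epsilon_{2n},\hat\epsilon_{2n+1})$.

  In the first equation the coefficient of $\hat\epsilon_{2n}$ is
  bounded away from zero, because $\Theta(-\infty)-\Theta(t)\leq C$ and
  $\bar y_n\geq1/C$ where $|\theta_{n-1}|\leq1$. The coefficient of
  $\hat\epsilon_{2n+1}$ is $O(Le^{-L/4})$, because for $t<t_n$ the
  function $\bar y_{n+1}$ is supported in $W_n$, where
  $\Theta(-\infty)-\Theta\geq L/4$. In the second equation the roles
  are exchanged, with $\theta_{n+1}$ in place of $\theta_{n-1}$. So the
  system has a bounded inverse. This solves \eqref{e:linz} with norm at
  most $L^C\|g\|$, and changes $f$ by at most $L^C\|g\|$.

  \emph{Step 2: the case $g=0$.} Take $\hat\epsilon=0$ and $\hat z_n$
  supported in $W_n$. Outside $W_{n-1}\cup W_n$, equation
  \eqref{e:liny} is $\hat y_n'=f_n$. We solve it on the three
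  complementary intervals, with value zero at $-\infty$, at the right
  end of $W_{n-1}$ and at $0$. This prescribes the values of $\hat y_n$
  and $\hat y_{n+1}$ at both ends of each $W_n$.

  In $W_n$ we use the variable $\theta=\theta_n$, and replace $\chi S$
  by $S$ and $h$ by $\tanh$. With $\hat z_n=S\zeta$, the equations
  become
  \begin{align*}
    \partial_\theta\hat y_n&=-S^2(2\zeta+\hat s_{2n})+f_n/L_n,\\
    \partial_\theta\hat y_{n+1}&=S^2(2\zeta+\hat r_{2n+1})+f_{n+1}/L_n,\\
    \partial_\theta\zeta&=\hat y_n-\hat y_{n+1}
      +\hat r_{2n}\tfrac{1-\tanh\theta}2
      -\hat s_{2n+1}\tfrac{1+\tanh\theta}2.
  \end{align*}
  Solve them first with zero parameters and zero data at $\theta=0$.
  Since $\int|\theta|S^2<\infty$, Gronwall's lemma gives
  $|\hat y_n|+|\hat y_{n+1}|\leq C\|f\|$ and
  $|\zeta|\leq C|\theta|\|f\|$. Next, for any constants
  $c_1,\dots,c_4$,
  \[
    \hat y_n=c_1+c_2\tanh\theta,\qquad
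    \hat y_{n+1}=c_3+c_4\tanh\theta,\qquad\zeta=0
  \]
  solves the homogeneous system. Indeed we can take
  $\hat s_{2n}=-2c_2$ and $\hat r_{2n+1}=2c_4$, and the last equation
  then determines $\hat r_{2n}$ and $\hat s_{2n+1}$. We add the
  solution of this form that produces the four prescribed end values.
  Finally we multiply $\hat z_n$ by $\chi(\theta_n)$. All the errors
  made are supported in $|\theta_n|\geq L/2-1$, inside $W_n$, and have
  norm at most $L^Ce^{-L/2}\|f\|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:dyadic}]
  Fix $L$ large and let $\delta_*=e^{-L}$. By Lemma~\ref{l:inverse} the
  map
  \[
    f\longmapsto f-\mathcal N_\nu(\bar{\mathbf x}+\mathcal Rf)
  \]
  sends the ball of radius $e^{-L/4}$ of $\mathcal V$ into itself and
  has Lipschitz constant at most $\frac12$ there. Its fixed point
  $f^\nu$ gives a solution $\mathbf x$ of \eqref{e:aux} within
  $L^Ce^{-L/4}$ of $\bar{\mathbf x}$.

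  By uniqueness, the fixed point $f^0$ for $\nu=0$ is invariant under
  the shift. Let $\Delta_n$ be the norm of the component $n$ of
  $f^\nu-f^0$. The map is local and $\nu_j/\lambda_j\to0$, so
  $\limsup_{n\to\infty}\Delta_n
  \leq\frac12\limsup_{n\to\infty}\Delta_n$. Hence $\Delta_n\to0$, and
  the sequences $r_j$, $s_j$, $\epsilon_j$ and $x_j(\cdot/\lambda_j)$
  settle.

  Now define
  \[
    A_0=1,\qquad A_{j+1}=A_j\sqrt{s_j/r_j},\qquad
    X_j=A_jx_j,\qquad\omega_j=\sqrt{r_js_j}\,I_j.
  \]
  Then \eqref{e:aux} becomes \eqref{e:dyadic}, with $\omega_j$ of the
  form \eqref{e:Q}. We have to control the numbers $A_j$, and this is
  the only place where the summability of $\nu_j/\lambda_j$ is used.
  The total energy that crosses the link $j$ is
  \[
    \mathcal F_j=2\int_{-\infty}^0\omega_jX_jX_{j+1}\,dt=e_jA_j^2,
    \qquad e_j=2s_j\int_{-\infty}^0I_jx_jx_{j+1}\,dt.
  \]
  Since $\int S^2(1\pm\tanh\theta)\,d\theta=1$, we have
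  $e_j\in[\frac12,2]$, and $e_j$ settles. As $X_j$ vanishes at
  $-\infty$ and at $0$,
  \[
    0\leq\mathcal F_{j-1}-\mathcal F_j
      =2\nu_j\int_{-\infty}^0X_j^2\,dt
      \leq C\frac{\nu_j}{\lambda_j}\mathcal F_j.
  \]
  Therefore $\mathcal F_j$ is bounded above and away from zero, and it
  converges as $j\to\infty$. So $A_j$ is bounded above and away from
  zero, and it settles. It follows that $a_j$ and $b_j$ are bounded and
  settle, and that claim~2 holds. Multiplying $X$ by a large constant,
  and dividing $a_j$, $b_j$ by it, we get $|a_j|,|b_j|\leq c_0$.

  The definition of $\mathcal U$ gives claim~1 for $p=2$. If it holds
  for some $p\geq2$, then Duhamel's formula from $-\infty$ gives it for
  $2p-1$. So it holds for all $p$. By claim~1 we may differentiate
  $\sum_jX_j^2$ term by term for $t<0$, and we find that it is
  non--increasing. It is bounded away from zero at the times $t_n$,
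  where $y_n$ is close to $\frac12$. This proves claim~3.
\end{proof}

\section{Solving for the remainder}\label{s:remainder}

In this section we prove Theorem~\ref{t:main}. By \eqref{e:conv} and
the monotonicity of $G$, the series $\sum_{j\geq1}G(N_j)^{-2}$
converges. Set
\[
  \nu_j=41^\sigma\lambda_j\bigl(G(N_j)^{-2}+j^{-2}\bigr)
    \quad(j\geq j_0),\qquad\nu_j=0\quad(j<j_0),
\]
with $j_0\geq1$ so large that $\nu_j\leq\delta_*\lambda_j$. Let $a_j$,
$b_j$, $X_j$ be given by Theorem~\ref{t:dyadic}, and let $\Omega_j$,
$\Phi_j$ be given by Theorem~\ref{t:embed} for these coefficients. Put
$\Omega=\bigcup_{j\geq j_0}\Omega_j$ and define the symbol by
\begin{equation}\label{e:symbol}
  m(k)^2=
  \begin{cases}
    \nu_j,&k\in\Omega_j,\ j\geq j_0,\\
    G(1)^{-2}|k|^{\sigma+\varepsilon},&k\notin\Omega.
  \end{cases}
\end{equation}
It is even and satisfies the bounds of Theorem~\ref{t:main}. Moreover
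\begin{equation}\label{e:floor}
  m(k)^2\geq c\,|k|^\sigma/\log^2(2+|k|).
\end{equation}
Let $\Pi$ be the projection onto the frequencies in $\Omega$, and let
$\Pi^\perp=I-\Pi$. Our approximate solution is
\[
  U(t)=\sum_{j\geq j_0}X_j(t)\Phi_j.
\]
It is smooth for $t<0$, and $\|U(t)\|\leq C$.

For a field $v$ and $N\in\{1,2,4,\dots\}$, let $v^N$ be its part with
$N\leq|k|<2N$, and set $\|v\|_\gamma=\sup_NN^\gamma\|v^N\|$. On fields
supported in $\Omega$ this norm is equivalent to
$\sup_jN_j^\gamma\|\Pi_jv\|$. We work on an interval $[t_0,0]$ with
$|t_0|$ small, and we let $\mathcal X_\gamma$ be the space of
time--dependent fields with continuous Fourier coefficients and
$\sup_t\|v(t)\|_\gamma<\infty$.

We do not know that $U$ is stable, and we do not need it. The next
proposition solves the linearized equation on $\Omega$ for a suitably
chosen initial value. As usual in constructions of blow-up of finite
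codimension, the reason is a compactness property of the linearized
operator.

\begin{proposition}\label{p:linear}
  There are $\gamma\in(0,\varepsilon/3)$ and $C>0$ such that the
  following holds when $|t_0|$ is small. For every
  $z\in\Pi\mathcal X_\gamma$ with $z(t_0)=0$ there is
  $v=\mathcal Sz\in\Pi\mathcal X_\gamma$, depending linearly on $z$,
  such that $\|v\|_{\mathcal X_\gamma}\leq C\|z\|_{\mathcal X_\gamma}$
  and
  \begin{equation}\label{e:linear}
    v(t)=z(t)+e^{-(t-t_0)A}v(t_0)
      +2\int_{t_0}^te^{-(t-t')A}\Pi B(U,v)(t')\,dt'.
  \end{equation}
\end{proposition}

We first study the limit of this problem at high frequency. By
Theorem~\ref{t:dyadic} there are functions $X_j^\infty$ with
$X_{j+2}^\infty(t)=X_j^\infty(\lambda_2t)$ that satisfy the bounds of
claim~1, and such that $\lambda_j\int|X_j-X_j^\infty|\,dt\to0$ as
$j\to\infty$. For $|l-j|\leq1$ define the compact operators
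\[
  V_{jl}^\infty(t)=\lambda_j\sum_{|i-j|\leq1}X_i^\infty(t)T_{jil}.
\]
They satisfy
\begin{equation}\label{e:Vbound}
  \|V_{jl}^\infty(t)\|\leq C_p\lambda_j(1+\lambda_j|t|)^{-p}
  \qquad\text{for all }p.
\end{equation}
Let $\mathcal Y_\gamma$ be the space of sequences $(W_j)_{j\in\Z}$ of
continuous functions $W_j:(-\infty,0]\to H_j$ with
$\sup_{j,t}N_j^\gamma\|W_j(t)\|<\infty$. On it we consider the bounded
operator
\[
  (\mathcal K^\infty W)_j(t)
    =\sum_{|l-j|\leq1}\int_{-\infty}^tV_{jl}^\infty(t')W_l(t')\,dt'.
\]

\begin{lemma}\label{l:fredholm}
  The operator $I-\mathcal K^\infty$ is invertible on
  $\mathcal Y_\gamma$ for all $\gamma$ outside a discrete subset of
  $\R$.
\end{lemma}

\begin{proof}
  We complexify all spaces. Let
  $\mathcal B=\prod_{j=0}^{R-1}C_b((-\infty,0];H_j)$, and associate with
  $W$ the sequence
  \[
    \mathbf W^n=\bigl(W_{j+nR}(\cdot/\lambda_{nR})\bigr)_{0\leq j<R}
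      \in\mathcal B,\qquad n\in\Z.
  \]
  The norm of $\mathcal Y_\gamma$ is equivalent to
  $\sup_n\rho^{\gamma Rn}\|\mathbf W^n\|$. Since
  $V^\infty_{j+R,l+R}(t)=\lambda_RV^\infty_{jl}(\lambda_Rt)$, the
  operator $\mathcal K^\infty$ takes the form
  \[
    \mathbf W^n\longmapsto
      K_{-1}\mathbf W^{n-1}+K_0\mathbf W^n+K_1\mathbf W^{n+1},
  \]
  with $K_i$ independent of $n$. The $K_i$ are compact on $\mathcal B$.
  Indeed each $V_{jl}^\infty$ is a limit in $L^1(dt)$ of compactly
  supported step functions with values of finite rank, and for those
  the Arzel\`a--Ascoli theorem applies.

  Let $K(\zeta)=\zeta^{-1}K_{-1}+K_0+\zeta K_1$. We claim that
  $I-K(\zeta)$ is injective for large $|\zeta|$. An element of its
  kernel gives a sequence with $W=\mathcal K^\infty W$ and
  $W_{j+R}(t/\lambda_R)=\zeta W_j(t)$. By \eqref{e:Vbound},
  \[
    \|W_j(t)\|\leq C_p|\zeta|^{j/R}(1+\lambda_j|t|)^{-p}
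    \qquad\text{for all }p.
  \]
  So for $|\zeta|\geq1$ the function $M(t)=\sup_j\|W_j(t)\|$ is locally
  bounded on $t<0$, and $M(t/\lambda_R)=|\zeta|M(t)$. On the other hand
  $\|V_{jl}^\infty(t)\|\leq C/|t|$, and Gronwall's lemma gives
  $M(t/\lambda_R)\leq C'M(t)$ with $C'$ independent of $\zeta$. Thus
  $W=0$ when $|\zeta|>\max\{1,C'\}$.

  By the analytic Fredholm theorem \cite{Ste1968}, an analytic family
  $I-K(\zeta)$ on a connected domain, with $K(\zeta)$ compact, is
  invertible off a discrete set as soon as it is invertible at one
  point. We apply this on $\C\setminus\{0\}$. For $\gamma$ outside a
  discrete set, $(I-K(\zeta))^{-1}$ is then analytic near the circle
  $|\zeta|=\rho^{-\gamma R}$. Its Laurent coefficients $G_n$ satisfy
  $\sum_n\rho^{-\gamma Rn}\|G_n\|<\infty$, and
  $\mathbf W^n\mapsto\sum_iG_i\mathbf W^{n+i}$ is the inverse of
  $I-\mathcal K^\infty$. Since $\mathcal K^\infty$ is real, so is the
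  inverse.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:linear}]
  Fix $\gamma\in(0,\varepsilon/3)$ outside the exceptional set. For
  $t<t_0$ let $V_{jl}=V_{jl}^\infty$. For $t\geq t_0$ let
  \[
    V_{jl}(t)=2E_j\Pi_jB(U(t),E_l^*\,\cdot\,)
  \]
  if $j,l\geq j_0$, and $V_{jl}(t)=0$ otherwise. Define
  \[
    (\mathcal KW)_j(t)=\sum_{|l-j|\leq1}\int_{-\infty}^t
      e^{-\nu_j|[t',t]\cap[t_0,0]|}\,V_{jl}(t')W_l(t')\,dt'.
  \]
  By \eqref{e:Vbound},
  \[
    \|\mathcal K-\mathcal K^\infty\|\leq C\sup_{|l-j|\leq1}
      \Bigl(\int_{t_0}^0\|V_{jl}-V_{jl}^\infty\|\,dt
      +\min\Bigl\{\nu_j|t_0|,\frac{\nu_j}{\lambda_j}\Bigr\}\Bigr).
  \]
  The expression in parentheses tends to zero as $j\to+\infty$,
  uniformly in $t_0$, by claims 1 and 4 of Theorem~\ref{t:embed}. It is
  also bounded by $C\lambda_j|t_0|$. Hence
  $\|\mathcal K-\mathcal K^\infty\|\to0$ as $t_0\uparrow0$, and
  $I-\mathcal K$ has a uniformly bounded inverse.

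  Given $z$, let $Z_j=E_j\Pi_jz$ for $j\geq j_0$ and $t\geq t_0$, and
  let $Z_j=0$ otherwise. Set $W=(I-\mathcal K)^{-1}Z$. For $t\geq t_0$,
  \[
    W_j(t)=Z_j(t)+e^{-\nu_j(t-t_0)}W_j(t_0)
      +\sum_l\int_{t_0}^te^{-\nu_j(t-t')}V_{jl}W_l\,dt'.
  \]
  We apply $E_j^*$ and use $E_j^*E_j=I$ and claim~1 of
  Theorem~\ref{t:embed}. This shows that
  $v=\sum_{j\geq j_0}E_j^*W_j$ solves \eqref{e:linear}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
  \emph{Step 1: bilinear estimates.} Young's inequality gives
  \[
    \|B(v^{N'},w^{N''})^N\|\leq
      CN\min\{N,N',N''\}^{d/2}\|v^{N'}\|\,\|w^{N''}\|.
  \]
  The left side vanishes unless the two largest of $N,N',N''$ are
  comparable. By summation,
  \begin{align}
    \|B(v,w)^N\|&\leq CN^{\sigma-b-b'}\|v\|_b\|w\|_{b'},
      &&0\leq b,b'<\tfrac d2,\ b+b'>0,\label{e:bil1}\\
    \|B(v,v)^N\|&\leq C_bN^{\sigma-\gamma-b}\|v\|_\gamma\|v\|_b,
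      &&b\geq\gamma.\label{e:bil2}
  \end{align}
  We also have $\|B(v,w)^N\|\leq CN^\sigma\|v\|\|w\|$, directly from
  the Cauchy--Schwarz inequality.

  \emph{Step 2: the fixed point.} The field $u=U+w$ solves
  \eqref{e:fourier} if and only if
  \[
    w'+Aw=2\Pi B(U,\Pi w)+\mathcal F_1(w)+\mathcal F_2(w),
  \]
  where
  \begin{align*}
    \mathcal F_1(w)&=\Pi B(U,U)-\sum_{j\geq j_0}Q_j(X)\Phi_j
      +2\Pi B(U,\Pi^\perp w)+\Pi B(w,w),\\
    \mathcal F_2(w)&=\Pi^\perp B(U+w,U+w).
  \end{align*}
  We work in the unit ball of the norm
  \[
    \|w\|_*=\|\Pi w\|_{\mathcal X_\gamma}
      +\|\Pi^\perp w\|_{\mathcal X_{2\gamma}}.
  \]
  By claim~3 of Theorem~\ref{t:embed}, the first two terms of
  $\mathcal F_1$ together are $O(N^{\sigma-1})$ at frequency $N$. The
  omission of $X_{j_0-1}$ from $U$ only adds a bounded term in the
  shell $j_0$. By Step~1 and $2\gamma<1$, on the unit ball
  \[
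    \|\mathcal F_1(w)^N\|\leq CN^{\sigma-2\gamma},\qquad
    \|\mathcal F_2(w)^N\|\leq CN^\sigma.
  \]
  The same bounds, multiplied by $\|w-\tilde w\|_*$, hold for the
  differences $\mathcal F_i(w)-\mathcal F_i(\tilde w)$.

  Let $\mathcal Gf=\int_{t_0}^te^{-(t-t')A}f\,dt'$. By \eqref{e:floor}
  and \eqref{e:symbol},
  \begin{align*}
    \|\mathcal G\mathcal F_1(w)\|_{\mathcal X_\gamma}
      &\leq C\sup_NN^{\sigma-\gamma}
        \min\{|t_0|,N^{-\sigma}\log^2(2+N)\},\\
    \|\mathcal G\mathcal F_2(w)\|_{\mathcal X_{2\gamma}}
      &\leq C\sup_NN^{\sigma+2\gamma}
        \min\{|t_0|,N^{-\sigma-\varepsilon}\},
  \end{align*}
  and likewise for differences. Both right sides tend to zero as
  $t_0\uparrow0$. So for small $|t_0|$ the map
  \[
    w\longmapsto\mathcal S\mathcal G\mathcal F_1(w)
      +\mathcal G\mathcal F_2(w)
  \]
  is a contraction of the unit ball. Its fixed point satisfies
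  $\|w\|_*\to0$ as $t_0\uparrow0$, and every Fourier coefficient of
  $u=U+w$ solves \eqref{e:fourier} on $(t_0,0)$.

  \emph{Step 3: smoothness.} Fix $t_1<0$. The norm $\|u(t)\|_\gamma$ is
  bounded on $[t_0,t_1]$. Suppose that $\|u(t)\|_b$ is bounded on
  $[t',t_1]$ for some $b\geq\gamma$. Then Duhamel's formula,
  \eqref{e:bil2} and \eqref{e:floor} show that $\|u(t)\|_{b+\gamma/2}$
  is bounded on $[t'',t_1]$ for every $t''>t'$. By iteration $u$ is
  smooth in space on $(t_0,0)$, locally uniformly in time. The symbol
  grows polynomially, so the equation gives smoothness in time as well.
  We take $t_0/2$ as the initial time, so that $T=|t_0|/2$.

  \emph{Step 4: blow-up.} As $t\uparrow0$ each $X_j(t)$ tends to zero,
  and so does $\sum_{j<j_0}X_j(t)^2$. Hence $U(t)\rightharpoonup0$. By
  claim~2 of Theorem~\ref{t:embed} and claim~3 of
  Theorem~\ref{t:dyadic}, $\|U(t)\|$ tends to a number $\ell>0$ that
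  does not depend on $t_0$. The remainder $w$ is continuous in $L^2$ on
  $[t_0,0]$, and $\sup_t\|w(t)\|\leq C\|w\|_*$. Therefore
  $u(t)\rightharpoonup u_T:=w(0)$, and
  \[
    \|u_T\|+\sup_{t_0\leq t<0}\bigl|\,\|u(t)\|-\ell\,\bigr|
      \longrightarrow0\qquad\text{as }t_0\uparrow0.
  \]
  For small $|t_0|$ this gives the two energy bounds of the theorem.
  Since $\varepsilon<\frac12$, they exclude strong convergence of
  $u(t)$ in $L^2$ along any sequence of times tending to the final
  time. By Rellich's theorem, $\|u(t)\|_{H^s}\to\infty$ for every
  $s>0$.
\end{proof}

\appendix
\section{Prescribing the triads by congruences}\label{s:arith}

We prove here the lemma used in Section~\ref{s:embed}. It combines two
familiar devices: a cover in which every edge lies in a single
triangle, in the spirit of Ruzsa and Szemer\'edi \cite{RuzSze1978}, and
the fact that two distinct lines of a finite plane form a direct sum.

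\begin{lemma}\label{l:arith}
  Let $\mathcal P$ be a finite set and let $\mathcal T$ be a finite
  non--empty list of three--element subsets of $\mathcal P$, with
  repetitions allowed. Then there are an integer $q$ and pairwise
  disjoint, non--empty symmetric sets
  \[
    S_\ell\subset\{r\in(\Z/q\Z)^2:r_1\neq0\},\qquad\ell\in\mathcal P,
  \]
  of equal cardinality, with the following property. For all
  $\ell,\ell',\ell''\in\mathcal P$ and all $r\in S_\ell$, the number of
  pairs $(r',r'')\in S_{\ell'}\times S_{\ell''}$ with $r'+r''=r$ equals
  the number of occurrences of $\{\ell,\ell',\ell''\}$ in $\mathcal T$.
\end{lemma}

\begin{proof}
  Let $(e_T)$ be the standard basis of $\F_3^{\mathcal T}$, with one
  vector for each entry of the list. We build a graph with vertex set
  $\mathcal P\times\F_3^{\mathcal T}$. Order each entry as
  $T=(\ell_0,\ell_1,\ell_2)$, and for every $\mathbf x$ draw the
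  triangle
  \[
    (\ell_0,\mathbf x),\qquad(\ell_1,\mathbf x+e_T),\qquad
    (\ell_2,\mathbf x+2e_T).
  \]
  The triangles drawn for a given $T$ are disjoint, and each vertex
  over an element of $T$ lies in exactly one of them. The graph has no
  other triangles. Indeed, three non--zero multiples of basis vectors
  can add up to zero only if they are multiples of the same $e_T$.

  Colour $(\ell,\mathbf x)$ by the sum of the coordinates of
  $\mathbf x$, and identify the three colours with the three non--zero
  vectors of $\F_2^2$. The vertices of a triangle have three different
  colours. For each pair of distinct non--adjacent vertices choose an
  odd prime $p$ larger than the number of vertices, with different
  primes for different pairs. Assign to every vertex $v$ a slope
  $t_{v,p}\in\F_p$, in such a way that the two vertices of this pair
  have the same slope and there is no other coincidence.

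  Let $q$ be twice the product of these primes. Let $S_v$ be the set of
  all $r\in(\Z/q\Z)^2$ that are congruent modulo $2$ to the colour of
  $v$ and satisfy
  \[
    r_1\not\equiv0,\qquad r_2\equiv t_{v,p}\,r_1\pmod p
  \]
  for every chosen prime $p$. These sets are symmetric and have equal
  cardinality. They are disjoint, since at least two primes were
  chosen.

  Suppose that $r'+r''=r$ with $r\in S_v$, $r'\in S_{v'}$ and
  $r''\in S_{v''}$. Modulo $2$ we see that the three colours are
  different, so the vertices are distinct. If two of them were not
  adjacent, then modulo the corresponding prime two of the vectors
  would lie on one line and the third outside it, which is impossible.
  So $v,v',v''$ form a triangle.

  Conversely, for a triangle the three lines are distinct modulo each
  prime. Then every non--zero point of one line is, in exactly one way,
  a sum of non--zero points of the other two. The same holds modulo
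  $2$. By the Chinese remainder theorem each $r\in S_v$ has exactly one
  representation in $S_{v'}+S_{v''}$. The sets
  $S_\ell=\bigcup_{\mathbf x}S_{(\ell,\mathbf x)}$ therefore have the
  required property.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ABL2026}
A.~Agresti, F.~Butori and E.~Luongo, \emph{Global smooth solutions by
high mode Lie-Transport noise for logarithmically hyperdissipative
Navier--Stokes equations}, arXiv:2606.28575.

\bibitem{BMR2014}
D.~Barbato, F.~Morandin and M.~Romito, \emph{Global regularity for a
slightly supercritical hyperdissipative Navier--Stokes system}, Anal.
PDE \textbf{7} (2014), 2009--2027; arXiv:1407.6734.

\bibitem{CDP2026}
A.~Cheskidov, M.~Dai and S.~Palasek, \emph{Cascade mechanisms for
Navier--Stokes blow-up}, arXiv:2609.26790.

\bibitem{ColHaf2021}
M.~Colombo and S.~Haffter, \emph{Global regularity for the
hyperdissipative Navier--Stokes equation below the critical order},
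J. Differential Equations \textbf{275} (2021), 815--836.

\bibitem{JeoLi2015}
I.-J.~Jeong and D.~Li, \emph{A blow-up result for dyadic models of the
Euler equations}, Comm. Math. Phys. \textbf{337} (2015), 1027--1034.

\bibitem{KatPav2005}
N.~H.~Katz and N.~Pavlovi\'c, \emph{Finite time blow-up for a dyadic
model of the Euler equations}, Trans. Amer. Math. Soc. \textbf{357}
(2005), 695--708.

\bibitem{KisZla2005}
A.~Kiselev and A.~Zlato\v s, \emph{On discrete models of the Euler
equation}, Int. Math. Res. Not. (2005), no.~38, 2315--2339.

\bibitem{LeiRen2026}
Z.~Lei and X.~Ren, \emph{A simplified proof of finite-time blowup of
Navier--Stokes with smooth forcing}, arXiv:2611.41379.

\bibitem{Lio1969}
J.-L.~Lions, \emph{Quelques m\'ethodes de r\'esolution des probl\`emes
aux limites non lin\'eaires}, Dunod, Paris, 1969.

\bibitem{Mil2023}
E.~Miller, \emph{Finite-time blowup for the Fourier-restricted Euler
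and hypodissipative Navier--Stokes model equations}, arXiv:2307.03434.

\bibitem{Mos1975}
J.~Moser, \emph{Finitely many mass points on the line under the
influence of an exponential potential -- an integrable system}, Lecture
Notes in Phys. \textbf{38}, Springer, 1975, 467--497.

\bibitem{OAI2026}
OpenAI, \emph{Finite time blowup for Navier--Stokes}, manuscript,
September 2026.

\bibitem{Pal2026}
S.~Palasek, \emph{Finite-time blow-up in an elementary model of the 3D
Navier--Stokes equations}, arXiv:2605.13827.

\bibitem{RuzSze1978}
I.~Z.~Ruzsa and E.~Szemer\'edi, \emph{Triple systems with no six points
carrying three triangles}, Colloq. Math. Soc. J\'anos Bolyai
\textbf{18} (1978), 939--945.

\bibitem{Ste1968}
S.~Steinberg, \emph{Meromorphic families of compact operators}, Arch.
Rational Mech. Anal. \textbf{31} (1968), 372--379.

\bibitem{Tao2009}
T.~Tao, \emph{Global regularity for a logarithmically supercritical
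hyperdissipative Navier--Stokes equation}, Anal. PDE \textbf{2} (2009),
361--366.

\bibitem{Tao2016}
T.~Tao, \emph{Finite time blowup for an averaged three-dimensional
Navier--Stokes equation}, J. Amer. Math. Soc. \textbf{29} (2016),
601--674.
\end{thebibliography}
\end{document}
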